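\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\IP{\mathrm{IP}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\CC{\mathcal{C}}
\newcommand\CE{\mathcal{E}}
\newcommand\CG{\mathcal{G}}
\newcommand\CH{\mathcal{H}}
\newcommand\CL{\mathcal{L}}
\newcommand\CP{\mathcal{P}}
\newcommand\CS{\mathcal{S}}
\newcommand\CU{\mathcal{U}}
\newcommand\CW{\mathcal{W}}
\newcommand\bB{\mathbf{B}}
\newcommand\bC{\mathbf{C}}
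\newcommand\bH{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\plim}{\mathop{p\text{-}\mathrm{lim}}}
\renewcommand{\d}{\,\mathsf{d}}

\begin{document}

\title[Uniform polynomial recurrence along $\IP$ sets]{A uniform lower bound for polynomial multiple recurrence along $\IP$ sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\IP$ polynomial Szemer\'edi theorem holds with a uniform constant. Given a set of density at least $\delta$ and finitely many polynomials vanishing at the origin, every $\IP$ set contains a parameter for which the associated configurations have density greater than $c$. The constant $c>0$ depends only on $\delta$, the number of polynomials, their degree, and the number of variables. For linear configurations this is a theorem of Furstenberg and Katznelson. For general polynomial configurations, Bergelson and McCutcheon proved positivity, but a lower bound independent of the $\IP$ set was available only under the density polynomial Hales--Jewett conjecture. The proof places all $\IP$ limits in one compact family of stationary processes and establishes multiple recurrence throughout this family, using box factors and concatenation.
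\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniform recurrence along an $\IP$}
Ergodic theory strengthens Szemer\'edi's theorem in two directions. It restricts the common difference to a thin set, and it produces many progressions with the same difference. The $\IP$ Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FK85} does both. Given a sequence $(n_j)_{j\in\N}$ in $\Z^m$, write $n_\alpha=\sum_{j\in\alpha}n_j$ for finite $\alpha\subseteq\N$. The sums $n_\alpha$ with $\alpha\neq\emptyset$ form an \emph{$\IP$}, and a subset of $\Z^m$ is \emph{$\IP^*$} if it meets every $\IP$. It follows from~\cite{FK85} (see also~\cite{BHMP}) that there is a constant $c=c(k,\delta)>0$ such that
\begin{equation}\label{eq:FK}
\{n\in\Z : d^*(E\cap(E-n)\cap\dots\cap(E-kn))>c\}
\end{equation}
is $\IP^*$ whenever the upper Banach density $d^*(E)$ is at least $\delta$. Kra and Shalom~\cite{KS} ask for the best such constant when $k=2$. They show that in the ergodic formulation it is smaller than any power of $\delta$ as $\delta\to0$, and they obtain optimal bounds for three and four terms along $\IP$s with rational spectrum. The corresponding constant over finite fields is studied in~\cite{Shalom}.

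For polynomial configurations, the two strengthenings are known separately. The polynomial Szemer\'edi theorem of Bergelson and Leibman~\cite{BL96} holds with a uniform constant when the parameter $n$ is unrestricted~\cite{BHMP}. Bergelson and McCutcheon~\cite{BM} showed that $n$ can be taken in any $\IP$, meaning that the polynomial analog of~\eqref{eq:FK} is $\IP^*$ for $c=0$, and Zorin-Kranich~\cite{ZK} extended this to nilpotent groups. These arguments give a positive limit along a sub-$\IP$ of each $\IP$. They give no control of this limit as the $\IP$ varies, even for a fixed set $E$.

Lower bounds are known in special cases: for a single polynomial~\cite{BFM}, for certain polynomial families along $\IP$s with rational spectrum~\cite{HS}, and for linearly independent polynomials if an exceptional set of parameters of density zero is allowed~\cite{BZ}. Such an exceptional set can contain an entire $\IP$. Indeed, Bergelson and Zelada~\cite{BZ} show that for any two or more distinct nonconstant polynomials vanishing at the origin, the large intersection property fails along some $\IP$ in some system. They also show that an amplified form of the $\IP$ polynomial Szemer\'edi theorem, conjectured in~\cite{BM}, follows from the density polynomial Hales--Jewett conjecture of~\cite{Ber96}. To our knowledge, that conjecture has been the only route to a polynomial analog of the constant in~\eqref{eq:FK}.

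We prove unconditionally that this constant exists.

\begin{theorem}\label{th:combinatorial}
For all $k,d,m\in\N$ and $\delta>0$ there exists $c=c(k,d,m,\delta)>0$ with the following property. Let $D\in\N$, let $P_1,\dots,P_k\colon\Z^m\to\Z^D$ be polynomials of degree at most $d$ with $P_i(0)=0$, and let $E\subseteq\Z^D$ satisfy $d^*(E)\geq\delta$. Then
\[
R=\bigl\{n\in\Z^m : d^*\bigl(E\cap(E-P_1(n))\cap\dots\cap(E-P_k(n))\bigr)>c\bigr\}
\]
is $\IP^*$. Moreover, for every sequence $(n_j)_{j\in\N}$ in $\Z^m$,
\begin{equation}\label{eq:density}
\liminf_{N\to\infty}2^{-N}\bigl|\{\alpha\subseteq\{1,\dots,N\}: n_\alpha\in R\}\bigr|>0.
\end{equation}
\end{theorem}

In the language of~\cite{KS}, inequality~\eqref{eq:density} says that $R$ has positive lower $\IP$-density, and no assumption on the spectrum of the generators is needed. For example, there is one constant $c(\delta)$ such that in every set of density $\delta$ in $\Z^2$ and along every $\IP$, the configurations $(x,y),(x+n^2,y),(x,y+n^3)$ have density greater than $c(\delta)$ for a positive proportion of the parameters $n$. Theorem~\ref{th:combinatorial} is derived from its ergodic counterpart.

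\begin{theorem}[Uniform $\IP$ polynomial Szemer\'edi theorem]\label{th:ergodic}
For all $k,d,m\in\N$ and $\delta>0$ there exists $c=c(k,d,m,\delta)>0$ such that for all $D$ and $P_1,\dots,P_k$ as above, every measure preserving action $T$ of $\Z^D$ on a probability space $(X,\mu)$, and every measurable $A\subseteq X$ with $\mu(A)\geq\delta$, the set
\[
\bigl\{n\in\Z^m:\mu\bigl(A\cap T^{-P_1(n)}A\cap\dots\cap T^{-P_k(n)}A\bigr)>c\bigr\}
\]
is $\IP^*$.
\end{theorem}

Uniformity is usually obtained by taking a limit of counterexamples. Here the $\IP$ changes from one counterexample to the next, so the limit is not an action of $\Z^D$. It is an action of a group of polynomials in infinitely many variables, and the finite generation on which~\cite{BFM,BM,ZK} rely is lost. In Section~\ref{sec:model} we isolate two families of identities between correlations that follow from finite generation and survive in the limit. We call processes satisfying them \emph{tame}, and reduce both theorems to multiple recurrence for tame processes (Theorem~\ref{th:tame}).

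Tameness says nothing directly about relative products over arbitrary factors, which the usual structure theory requires. In Section~\ref{sec:factors} we therefore build a tower out of the box factors of Host~\cite{Host} alone. We show that each step is compact along one subgroup and independent in the remaining directions. The second property uses the PET induction of Bergelson~\cite{Ber87} and concatenation of box factors, which was introduced by Tao and Ziegler~\cite{TZ} and put in relative form in~\cite{DKKST}. In Section~\ref{sec:lifting} we lift recurrence through each step, following the scheme of~\cite{FK78,BL96}. No earlier Szemer\'edi type theorem is used.

\subsection{Open questions}
The proof gives no explicit value for $c$, and it does not determine the optimal constant asked for in~\cite{KS}. For $k=1$, any $c<\delta^2$ works~\cite{BFM}, which suggests the following question.

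\begin{question}
Can the constant in Theorem~\ref{th:ergodic} be taken to depend only on $k$ and $\delta$?
\end{question}

The density polynomial Hales--Jewett conjecture implies more than we prove, namely that a bounded number of generators suffices~\cite{BZ}. Our verification of tameness uses infinitely many generators in an essential way.

\begin{question}
Are there $r\in\N$ and $c>0$, depending only on $k,d,m,\delta$, such that the set in Theorem~\ref{th:ergodic} meets the set of nonempty finite sums of any $r$ elements of $\Z^m$?
\end{question}

\section{Background}\label{sec:background}

\subsection{Box factors}
Let $\Gamma$ be a countable abelian group acting by measure preserving transformations $T^\gamma$ on a standard probability space $(X,\mu)$. Functions are real valued and $T^\gamma f=f\circ T^\gamma$. For a subgroup $H$, let $E_H$ denote conditional expectation onto the $H$-invariant sets. Thus $E_Hf$ is the unique $H$-invariant element in the closed convex hull of $\{T^hf:h\in H\}$.

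For a list $\bH=(H_1,\dots,H_\ell)$ of subgroups, the \emph{cubic measure} $\mu^{\bH}$ on $X^{\{0,1\}^\ell}$ is defined inductively. For the empty list it is $\mu$, and $\mu^{\bH,H}$ is the relatively independent self-joining of $\mu^{\bH}$ over the sets invariant under the diagonal action of $H$. For bounded $f$, set
\[
\Lambda_{\bH}(f)=\int\prod_{\epsilon\in\{0,1\}^\ell}f(x_\epsilon)\d\mu^{\bH}.
\]
A \emph{dual function} for $\bH$ is a function on $X$ of the form $\E_{\mu^{\bH}}(\prod_{\epsilon\neq0}f_\epsilon(x_\epsilon)\mid x_0)$ with $|f_\epsilon|\leq1$. We use the following standard facts (see~\cite{Host} and~\cite{TZ}).
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Permuting the list only permutes the coordinates of $\mu^{\bH}$. This measure is invariant under the diagonal action of $\Gamma$, and under $H_i$ acting on the coordinates with $\epsilon_i=0$.
\item\label{B2} Write $\Delta_hf=\prod_\epsilon T^{\epsilon_1h_1+\dots+\epsilon_\ell h_\ell}f$, and let $\E_h$ denote the iterated limit of averages along F\o lner sequences in $H_1,\dots,H_\ell$. Then
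\[
\Lambda_{\bH}(f)=\E_h\int\Delta_hf\d\mu,\qquad \Lambda_{\bH,H}(f)=\E_h\|E_H\Delta_hf\|_2^2 .
\]
\item\label{B3} There is a $\Gamma$-invariant $\sigma$-algebra $Z(\bH)$, the \emph{box factor}, such that $L^2(Z(\bH))$ is the closed span of the dual functions, and $\E(f\mid Z(\bH))=0$ if and only if $\Lambda_{\bH}(f)=0$.
\end{enumerate}
The box factor of the empty list is trivial, and $Z(H)$ consists of the $H$-invariant sets. By~\ref{B2} and~\ref{B3}, the factor $Z(\bH)$ can only grow when an entry is added to the list or replaced by a smaller subgroup.

Given a list $\bB$ and a family $\CH$ of subgroups, let $Z_{\bB}[\CH]$ denote the join of the directed family of factors $Z(\bB,\bH)$, where $\bH$ ranges over all finite lists from $\CH$ with repetitions allowed. The next lemma is a form of the relative concatenation theorem of~\cite{DKKST}. As we need it for infinitely generated subgroups, we include a proof in Appendix~\ref{app:concat}.

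\begin{lemma}[Relative concatenation]\label{lem:concat}
Suppose that $H+H'$ contains a member of $\CH$ whenever $H\in\CG$ and $H'\in\CG'$. Then $Z_{\bB}[\CH\cup\CG]$ and $Z_{\bB}[\CH\cup\CG']$ are relatively independent over $Z_{\bB}[\CH]$.
\end{lemma}

\subsection{Idempotent ultrafilters}
An ultrafilter $p$ on $\Z^m$ is \emph{idempotent} if
\[
\plim_n F(n)=\plim_n\plim_{n'}F(n+n')
\]
for all bounded $F$. Every $\IP$ belongs to an idempotent ultrafilter (see~\cite{HiSt}). A statement about an ordered tuple of variables in $\Z^m$ holds \emph{almost surely} if its indicator has iterated $p$-limit $1$. Throughout, the limit in a later variable is taken first.

Let $\CP$ denote the finitely generated group of polynomials $\Z^m\to\Z^D$ of degree at most $d$ with integer coefficients and zero constant term.

\begin{theorem}[Bergelson, Furstenberg, and McCutcheon~\cite{BFM}]\label{th:BFM}
Let $U$ be a unitary representation of $\Z^D$ and let $p$ be idempotent. Then the weak limits $Q_h=\plim_nU^{h(n)}$, for $h\in\CP$, are commuting orthogonal projections. For each vector $\psi$, the set $\{h\in\CP:Q_h\psi=\psi\}$ is a subgroup.
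\end{theorem}

\begin{proof}
Since~\cite{BFM} is phrased in terms of $\IP$ limits, we recall the argument. The operators $Q_h$ commute with $U$ and with each other. The equality $Q_h\psi=\psi$ means that $U^{h(n)}\psi\to\psi$ in norm, which gives the last assertion.

We use induction on the degree of $h$. The polynomials of smaller degree form a group $\CP'$ with countably many subgroups. The Hilbert space therefore splits into invariant subspaces indexed by subgroups $V\leq\CP'$, on which $Q_{h'}$ is the identity for $h'\in V$ and is zero for $h'\in\CP'\setminus V$. Consider one such subspace and set $h_n(x)=h(n+x)-h(n)-h(x)$, so that $h_n\in\CP'$. If $h_n\in V$ almost surely, then $Q_h=Q_h^2$. Otherwise $\plim_n\plim_x\langle U^{h(n+x)}\psi,U^{h(x)}\psi\rangle=0$ for all $\psi$, and $Q_h=0$ by the van der Corput lemma for idempotent ultrafilters. Thus $Q_h$ is an idempotent contraction, and so it is an orthogonal projection.
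\end{proof}

\subsection{The coloring theorem}
We use the polynomial Hales--Jewett theorem in the following form.

\begin{theorem}[Bergelson and Leibman~\cite{BL99}]\label{th:PHJ}
For all $b,d,C\in\N$ there exists $N\in\N$ with the following property. Let $v_1,\dots,v_b$ be maps from the subsets of $\{1,\dots,N\}$ to an abelian group, of the form
\[
v_i(\alpha)=\sum_{e\subseteq\alpha,\ 1\leq|e|\leq d}g_{i,e}.
\]
Then the group generated by their values contains a finite set $\CW$ such that for every coloring of $\CW$ with $C$ colors, there are an element $v$ and a set $\alpha\neq\emptyset$ for which $v+v_1(\alpha),\dots,v+v_b(\alpha)$ lie in $\CW$ and have the same color.
\end{theorem}

One takes for $\CW$ the set of sums $\sum_eg_{i(e),e}$, where $0\leq i(e)\leq b$ and $g_{0,e}=0$.

\section{A stationary model for $\IP$ limits}\label{sec:model}

\subsection{Polynomials in infinitely many variables}
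Fix $m,d,D$. For each \emph{index} $a\in\Q$, let $x_a$ be an $m$-tuple of indeterminates, which we refer to as one \emph{variable}. Variables are ordered by their indices. For $S\subseteq\Q$, let $\Gamma_S$ be the additive group of polynomials in $(x_a)_{a\in S}$ with coefficients in $\Z^D$, degree at most $d$, and zero constant term. From now on $\Gamma=\Gamma_\Q$, and $K_S=K\cap\Gamma_S$ for a subgroup $K\leq\Gamma$.

By an \emph{interval} we mean the set of rationals between two distinct irrational numbers. For nonempty $S,S'\subseteq\Q$ we write $S<S'$ if $\sup S<\inf S'$. For intervals, $J'\Subset J$ means that both endpoints of $J'$ lie strictly between those of $J$. Let $\Aut$ denote the group of increasing bijections of $\Q$. Its elements extend to $\R$ and act on $\Gamma$ by relabeling variables.

For a finite set $\alpha\subseteq\Q$, write $x_\alpha=\sum_{a\in\alpha}x_a$. A \emph{substitution} replaces $x_{a_1},\dots,x_{a_N}$, where $a_1<\dots<a_N$, by $x_{\alpha_1},\dots,x_{\alpha_N}$, where $\alpha_1<\dots<\alpha_N$ are nonempty. The images of $\gamma\in\Gamma$ under substitutions are its \emph{instances}. A subgroup of $\Gamma$ is \emph{stable} if it contains all instances of its elements. Grouping the monomials of $\gamma$ according to the exact set of variables they involve, we write $\gamma$ as the sum of its \emph{components}.

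\begin{lemma}\label{lem:stable}
Let $K$ be a stable subgroup.
\begin{enumerate}
\item\label{st1} The group $K$ is closed under setting variables equal to zero, and under taking components.
\item\label{st2} There is no infinite strictly increasing chain of stable subgroups.
\item\label{st3} For $g\in\Gamma$, the group $L$ generated by $K$ and the instances of $g$ is stable. For every interval $J$, the group $L_J$ is generated by $K_J$ and the instances of $g$ lying in $\Gamma_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $\gamma\in K$ as a polynomial in $x_a$, and let $S$ consist of $d+1$ indices close to $a$. Then $\sum_{\alpha\subseteq S}(-1)^{|\alpha|}\gamma(x_\alpha)=0$, and the terms with $\alpha\neq\emptyset$ lie in $K$. Hence $\gamma(0)\in K$, and inclusion-exclusion gives~\eqref{st1}. A component involves at most $d$ variables, so $K$ is determined by its intersection with the finitely generated group $\Gamma_{\{1,\dots,d\}}$. This gives~\eqref{st2}. In~\eqref{st3}, the group $L$ is stable because substitutions are additive and closed under composition. Write $\gamma\in L_J$ as a finite combination of generators of $L$. To conclude, apply an element of $\Aut$ that fixes the indices of $\gamma$ and moves all indices in this combination into $J$.
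\end{proof}

\subsection{Stationary measures}
The group $\Gamma$ acts on $\Omega=\{0,1\}^\Gamma$ by $(T^\gamma\omega)(\gamma')=\omega(\gamma+\gamma')$. Set $A_0=\{\omega:\omega(0)=1\}$. In the spirit of~\cite{FK91}, we call a $\Gamma$-invariant probability measure $\nu$ on $\Omega$ \emph{stationary} if the joint law of $\omega(\gamma_1),\dots,\omega(\gamma_k)$ is unchanged when one substitution is applied to all of the $\gamma_i$. In particular, $\Aut$ preserves $\nu$.

Let $T$ be an action of $\Z^D$ on $(X,\mu)$, let $A\subseteq X$ be measurable, and let $p$ be idempotent. The \emph{associated measure} on $\Omega$ is defined by
\begin{equation}\label{eq:associated}
\nu\Bigl(\bigcap_iT^{-\gamma_i}A_0\Bigr)=\plim_{n_1}\dots\plim_{n_N}\mu\Bigl(\bigcap_iT^{-\gamma_i(n_1,\dots,n_N)}A\Bigr),
\end{equation}
where $n_1,\dots,n_N$ are values for the variables of the $\gamma_i$, listed in increasing order. Its finite dimensional laws are limits of probability laws and are consistent. It is $\Gamma$-invariant because $\mu$ is invariant, and it is stationary because $p$ is idempotent.

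Let $\nu$ be stationary. A \emph{cylinder function} is a function of finitely many coordinates $\omega(\gamma)$, and its indices are those occurring in these $\gamma$. For an interval $J$, a function is \emph{$J$-free} if it is measurable, modulo null sets, with respect to the coordinates in $\Gamma_{\Q\setminus J}$. A set or function is \emph{symmetric} if it is fixed, modulo null sets, by every element of $\Aut$. We let $\CS$ denote the $\sigma$-algebra of symmetric sets, and note that $A_0\in\CS$.

\begin{lemma}\label{lem:symmetric}
Let $\Xi$ be a finite set of irrationals and let $\Aut_\Xi\leq\Aut$ be its stabilizer. Every $\Aut_\Xi$-invariant $F\in L^2(\nu)$ is symmetric. Every symmetric function in $L^2(\nu)$ is $J$-free for all intervals $J$.
\end{lemma}

\begin{proof}
Choose an interval in each component of $\R\setminus\Xi$. We can approximate $F$ by a cylinder function and use $\Aut_\Xi$ to move its indices into the chosen intervals. Thus $F$ is a limit of cylinder functions with indices in these intervals, however they are chosen. Taking $\Xi=\emptyset$ gives the second assertion.

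It also follows that $F$ is fixed by all elements of $\Aut$ supported in sufficiently short intervals. A product of such elements can be made to agree with a given $\pi\in\Aut$ on the indices of a given cylinder function $F'$. Hence $\|\pi F-F\|_2\leq2\|F-F'\|_2$ for every $F'$, and $F$ is symmetric.
\end{proof}

In particular, conditional expectation onto an $\Aut_\Xi$-invariant $\sigma$-algebra takes symmetric functions to symmetric functions.

\subsection{Tame measures}
We now record the consequences of finite generation that pass to limits. Increasing $N$-tuples of variables $w^1,\dots,w^r$ are \emph{parallel} if they are pairwise disjoint and, for each $i<N$, all of their $i$th entries precede all of their $(i+1)$st entries.

\begin{lemma}\label{lem:generation}
For all $N,\rho\geq0$ there exists $r=r(N,\rho)$, depending also on $m$ and $d$ but not on $p$, with the following property. Let $\phi\colon(\Z^m)^N\to\Z^\rho$ be a polynomial of degree at most $d$ with integer coefficients. Let $w^1,\dots,w^r$ be parallel $N$-tuples and let $w$ be an increasing $N$-tuple to the right of all of them. Then almost surely $\phi(w)$ lies in the group generated by $\phi(w^1),\dots,\phi(w^r)$.
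\end{lemma}

\begin{proof}
For $N=0$ take $r=1$. For $N\geq1$, write $w^j=(v^j,x_j)$ and $w=(v,x)$, numbering the tuples so that $x_1<\dots<x_r$. Let $V_j$ be the group generated by $\phi(w^1),\dots,\phi(w^j)$. Call $j$ \emph{settled} if $\phi(v^j,x)\in V_j$ for almost all $x$.

Fix the values of the variables preceding $x_j$, which include $v^1,\dots,v^r$. Suppose that $\phi(v^j,x)$ lies in the rational span of $V_{j-1}$ for almost all $x$. The integer points in this span form finitely many cosets of $V_{j-1}$, so $\phi(v^j,x)$ lies in one coset for almost all $x$. Thus $j$ is settled for almost all $x_j$. In the remaining case, $V_j$ has larger rank than $V_{j-1}$ for almost all $x_j$. It follows that almost surely at least $r-\rho$ values of $j$ are settled. Since $p$ is an ultrafilter, there is a fixed set $S$ of $r-\rho$ values that are almost surely settled.

The map $v\mapsto\phi(v,\cdot)$ is a polynomial with values in a group $\Z^{\rho'}$ of polynomials, where $\rho'$ depends only on $\rho,m,d$. Take $r=\rho+r(N-1,\rho')$. By induction, $\phi(v,\cdot)$ is almost surely an integer combination of the $\phi(v^j,\cdot)$ with $j\in S$. Evaluating at $x$, we obtain that $\phi(v,x)\in V_r$ almost surely.
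\end{proof}

Set $r(N)=r(N,\operatorname{rank}\CP)$. A polynomial $g(w;x)\in\Gamma$ is \emph{pointed} if its \emph{parameter} $w$ is an increasing tuple of variables preceding the variable $x$, and $g(w;0)=0$.

\begin{definition}[Tame measures]\label{def:tame}
A stationary measure is \emph{tame} if the following holds. Let $g$ be pointed with a parameter of length $N$, let $J$ be an interval, let $w^1,\dots,w^r$ be parallel $N$-tuples to the left of $J$, and let $a<b_1<\dots<b_r$ be indices in $J$. Set $\tau=\sum_{j=1}^rg(w^j;x_{b_j})$. Then
\begin{equation}\label{eq:tame}
\langle T^{\theta+\tau}\Psi,\Psi'\rangle=\langle T^{\tau}\Psi,\Psi'\rangle
\end{equation}
for all $J$-free $\Psi,\Psi'\in L^2(\nu)$, in each of these two cases:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $r=1$ and $\theta=g(w^1;x_a)$;
\item\label{T2} $r=r(N)$ and $\theta=g(w;x_a)$, where the indices of $w$ lie in $J$ and precede $a$.
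\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:tame}
The tame measures form a weak$^*$ compact set that contains every measure of the form~\eqref{eq:associated}.
\end{proposition}

\begin{proof}
It suffices to test~\eqref{eq:tame} on cylinder functions with no index in $J$. Thus tameness, like stationarity, is a closed condition.

Let $\nu$ be given by~\eqref{eq:associated} and let $\Psi,\Psi'$ be such cylinder functions. Fix values for the variables to the left of $J$. Let $\Gamma'$ be the group of polynomials in the variables to the right of $J$, with constant terms allowed. As in~\eqref{eq:associated}, the limits in these variables define an invariant measure on $\{0,1\}^{\Gamma'}$. The constant polynomials give a unitary representation $U$ of $\Z^D$ on its $L^2$ space, and $\Psi,\Psi'$ become vectors $\psi,\psi'$ in this space.

Set $h_j=g(w^j;\cdot)\in\CP$ and $\psi^*=Q_{h_1}\cdots Q_{h_r}\psi$. In case~\ref{T1} set $h=h_1$. In case~\ref{T2}, fix also the value of $w$ and set $h=g(w;\cdot)$. After the limits in $x_{b_r},\dots,x_{b_1},x_a$ are taken, the two sides of~\eqref{eq:tame} become $\langle Q_h\psi^*,\psi'\rangle$ and $\langle\psi^*,\psi'\rangle$. By Theorem~\ref{th:BFM}, they agree whenever $h$ lies in the group generated by $h_1,\dots,h_r$. This always holds in case~\ref{T1}, and by Lemma~\ref{lem:generation} it holds almost surely in case~\ref{T2}.
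\end{proof}

For a pointed polynomial $g$ and a parameter $w$ to the left of $J$, let $G(g,w,J)$ be the group generated by the elements $g(w;x_\alpha)$ with $\alpha\subseteq J$. We use tameness only through the next lemma.

\begin{lemma}\label{lem:tame}
Let $\nu$ be tame, let $g$ be pointed with a parameter of length $N$, and let $\Psi\in L^2(\nu)$ be $J$-free.
\begin{enumerate}
\item\label{ta1} If $w$ lies to the left of $J$ and $G=G(g,w,J)$, then for distinct $a,b\in J$,
\[
\langle T^{g(w;x_a)}\Psi,T^{g(w;x_b)}\Psi\rangle=\|E_G\Psi\|_2^2.
\]
\item\label{ta2} If $w^1,\dots,w^{r(N)}$ are parallel and lie to the left of $J$, and $G=\sum_jG(g,w^j,J)$, then $E_G\Psi$ is invariant under every instance of $g$ in $\Gamma_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By stationarity, the vectors $T^{g(w;x_b)}\Psi$, for $b\in J$, have a common pairwise inner product. Hence their averages over finite sets $S\subseteq J$ converge in norm as $|S|\to\infty$. The limit $\Psi^*$ does not depend on the choice of the sets, and the common inner product equals $\|\Psi^*\|_2^2$.

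Let $J'\Subset J$ and $a\in J'$. Taking $S$ outside $J'$ shows that $\Psi^*$ is $J'$-free. We apply~\ref{T1} on $J'$ with $\Psi'=\Psi^*$ and average over $b_1$, obtaining
\[
\langle T^{g(w;x_a)}\Psi^*,\Psi^*\rangle=\|\Psi^*\|_2^2.
\]
By stationarity, the same holds with $x_a$ replaced by $x_\alpha$ for any nonempty $\alpha\subseteq J'$. Since $J'$ is arbitrary, $\Psi^*$ is $G$-invariant. It lies in the closed convex hull of the $G$-orbit of $\Psi$, so $\Psi^*=E_G\Psi$. This proves~\eqref{ta1}.

For~\eqref{ta2}, let $r=r(N)$, let $E_j$ be the projection associated to $G(g,w^j,J)$, and let $M_j$ be the average of the operators $T^{g(w^j;x_b)}$ over $b\in S_j$. These are commuting contractions, and so
\[
\|M_1\cdots M_r\Psi-E_G\Psi\|_2\leq\sum_j\|M_j\Psi-E_j\Psi\|_2.
\]
The right side tends to zero as the sets $S_j\subseteq J$ become large. As before, $E_G\Psi$ is $J'$-free for all $J'\Subset J$. We apply~\ref{T2} on $J'$ with $\Psi'=E_G\Psi$, and average over sets $S_1<\dots<S_r$ in $J'$ to the right of $a$. This gives $\langle T^\theta E_G\Psi,E_G\Psi\rangle=\|E_G\Psi\|_2^2$. By stationarity, this identity holds for all instances $\theta$ of $g$ in $\Gamma_{J'}$, and~\eqref{ta2} follows.
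\end{proof}

\subsection{Recurrence for tame measures}
A \emph{block} is an increasing tuple of variables. Let $\gamma(y)\in\Gamma$ be a polynomial in a block $y$. We write
\[
\gamma^{[N]}=\gamma(y_1+\dots+y_N),
\]
where $y_1<\dots<y_N$ are blocks of the same length as $y$, added entry by entry. Any two choices of these blocks differ by an element of $\Aut$.

\begin{definition}
A set $A\in\CS$ is \emph{recurrent} if for every block $y$ and every finite family $\gamma_1(y),\dots,\gamma_k(y)\in\Gamma$, there exists $N\geq1$ such that $\nu\bigl(\bigcap_iT^{-\gamma_i^{[N]}}A\bigr)>0$.
\end{definition}

We may view $\gamma_i^{[N_0]}$ as a polynomial in the single block $(y_1,\dots,y_{N_0})$. Applying the definition to these polynomials shows that $N$ can be taken arbitrarily large.

\begin{theorem}\label{th:tame}
If $\nu$ is tame, then every symmetric set of positive measure is recurrent.
\end{theorem}

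This is proved in Sections~\ref{sec:factors} and~\ref{sec:lifting}. We first deduce the main results.

\begin{proof}[Proof of Theorem~\ref{th:ergodic}]
Choose $q\in\N$ such that the polynomials $P_i(qn)$ have integer coefficients. Every $\IP$ contains an $\IP$ with generators in $q\Z^m$, so we may assume that the $P_i$ have integer coefficients. Let $e_{i,\beta}$ be a basis of a free abelian group, where $1\leq i\leq k$ and $\beta$ ranges over the multi-indices with $1\leq|\beta|\leq d$. Let $e_{i,\beta}$ act on $X$ as the coefficient of $n^\beta$ in $P_i$ does. This reduces us to the family $P_i(n)=\sum_\beta n^\beta e_{i,\beta}$, for which $D$ and the $P_i$ depend only on $k,d,m$. Set $P_0=0$.

Suppose that no constant works. Then for each $j\in\N$ there are a system, a set $A$ of measure at least $\delta$, and an $\IP$ on which $\mu(\bigcap_{i=0}^kT^{-P_i(n)}A)\leq1/j$. Take an idempotent ultrafilter containing this $\IP$, and let $\nu_j$ be the associated measure. By Proposition~\ref{prop:tame}, any weak$^*$ limit point $\nu$ of the $\nu_j$ is tame. It satisfies
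\[
\nu(A_0)\geq\delta\qquad\text{and}\qquad\nu\Bigl(\bigcap_{i=0}^kT^{-P_i(x_1)}A_0\Bigr)=0.
\]
By stationarity, the last equality persists when $x_1$ is replaced by $x_1+\dots+x_N$. This contradicts Theorem~\ref{th:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:combinatorial}]
By Furstenberg's correspondence principle and Theorem~\ref{th:ergodic}, the set $R$ is $\IP^*$. Suppose that~\eqref{eq:density} fails. Then for each $M$, the proportion of sets $\beta\subseteq\{M+1,\dots,N\}$ such that $n_{\alpha\cup\beta}\in R$ for some $\alpha\subseteq\{1,\dots,M\}$ tends to zero along a subsequence of $N$. We can therefore choose nonempty sets $\beta_1<\beta_2<\cdots$ inductively such that the $\IP$ generated by $(n_{\beta_j})_{j\in\N}$ misses $R$, a contradiction.
\end{proof}

\section{Factors of a tame process}\label{sec:factors}

\subsection{The induction}\label{sec:setup}
Fix a tame measure $\nu$. For stable subgroups $K_1,\dots,K_\ell$, choose intervals $I_1<\dots<I_\ell$ and consider
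\[
\CS\cap Z\bigl((K_1)_{I_1},\dots,(K_\ell)_{I_\ell}\bigr).
\]
This $\sigma$-algebra does not depend on the intervals, since $\Aut$ acts transitively on the possible choices. We say that $(K_1,\dots,K_\ell)$ is \emph{good} if all of its sets of positive measure are recurrent. The empty list is good.

\begin{proposition}\label{prop:step}
Let $K$ be a stable subgroup. If a list $(K_2,\dots,K_\ell)$ is good, then so is $(K,K_2,\dots,K_\ell)$.
\end{proposition}

The box factor of the zero subgroup is the full $\sigma$-algebra. Thus Theorem~\ref{th:tame} is the case $K=\{0\}$ and $\ell=1$.

By Lemma~\ref{lem:stable}\eqref{st2}, we may assume that Proposition~\ref{prop:step} holds, for all lists, for every stable subgroup strictly containing $K$. For the rest of the proof, we fix a good list $(K_2,\dots,K_\ell)$ and intervals $I<I_2<\dots<I_\ell$. Set
\begin{gather*}
\bB=\bigl((K_2)_{I_2},\dots,(K_\ell)_{I_\ell}\bigr),\qquad Z=Z(\bB,K_I),\\
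\CL=\{L_J: L\supsetneq K\text{ is stable and }J\subseteq I\text{ is an interval}\},\\
Y[\CH]=Z_{\bB}[\CL\cup\CH],\qquad Y=Y[\emptyset].
\end{gather*}
Let $\Aut_0$ be the stabilizer of the endpoints of $I,I_2,\dots,I_\ell$. It preserves $K_I$, $Z$, and $Y$. We also fix $A\in\CS\cap Z$ with $\nu(A)>0$, which we must show is recurrent, and we set
\[
f=\one_A-\E(\one_A\mid Y).
\]
By Lemma~\ref{lem:symmetric}, the function $f$ is symmetric.

\begin{lemma}\label{lem:base}
Every set $B\in\CS\cap Y$ of positive measure is recurrent.
\end{lemma}

\begin{proof}
Consider a family of $k$ polynomials. Choose a list $\bH$ from $\CL$ such that $\E(\one_B\mid Z(\bB,\bH))$ is very close to $\one_B$. Shrinking the intervals of $\bH$ only improves the approximation, so we may assume that they have disjoint closures. The set
\[
B'=\{\E(\one_B\mid Z(\bB,\bH))>1-1/(2k)\}
\]
has positive measure, and it is symmetric by Lemma~\ref{lem:symmetric}. Applying the induction hypothesis once for each entry of $\bH$, from right to left, shows that $B'$ is recurrent. Finally, $\nu(\bigcap_{i=1}^kT^{-\gamma_i}B)\geq\frac12\nu(\bigcap_{i=1}^kT^{-\gamma_i}B')$ for all $\gamma_1,\dots,\gamma_k\in\Gamma$.
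\end{proof}

\subsection{Compactness along $K$}
Let $(\nu_\omega)$ be the disintegration of $\nu$ over $Y$. Call a bounded function $\varphi$ \emph{almost periodic} if for every $\varepsilon>0$ there exists $C\in\N$ with the following property: for every finite $S\subseteq K_I$ and almost every $\omega$, the functions $T^s\varphi$, for $s\in S$, can be divided into $C$ classes of diameter at most $\varepsilon$ in $L^2(\nu_\omega)$.

Fix an interval $I'\Subset I$. Let $\CC$ be the $\sigma$-algebra generated by $Y$ and the sets $T^sA$ with $s\in K_I$. It is invariant under $K_I$ and $\Aut_0$. Let $\CE$ consist of the sets in $\CC$ that are fixed by all elements of $\Aut$ supported in $I'$.

\begin{lemma}\label{lem:compact}
The function $\one_A$ is an $L^2$ limit of symmetric almost periodic functions. Furthermore, $\CC=Y\vee\CE$.
\end{lemma}

\begin{proof}
We use a version of the uniformly almost periodic functions of Tao~\cite{Tao}. Let $\CU$ be the set of $\varphi\in L^2(\nu)$ with the following property. For every $\eta>0$, there are finitely many functions $F_j$ with $|F_j|\leq1$ and a probability vector $(\lambda_j)$ such that for each $s\in K_I$,
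\begin{equation}\label{eq:UAP}
\Bigl\|T^s\varphi-\sum_j\lambda_jc_{j,s}F_j\Bigr\|_2<\eta
\end{equation}
for some $Y$-measurable functions $c_{j,s}$ with $|c_{j,s}|\leq1$. The set $\CU$ is closed, convex, invariant under $\Aut_0$, and equal to $-\CU$. Its elements are bounded by $1$.

We claim that $\CU$ contains every dual function $\varphi$ for $(\bB,K_I)$. Working with the measure $\nu^{\bB}$, we can write $\varphi=\E(\Phi_0\cdot E_{K_I}\Phi_1\mid x_0)$. Here $\Phi_0$ and $\Phi_1$ are tensor products of functions bounded by $1$, and $\Phi_0$ does not involve the coordinate $x_0$. For $s\in K_I$, we have $T^s\varphi=\E(T^s\Phi_0\cdot E_{K_I}\Phi_1\mid x_0)$. Approximate $E_{K_I}\Phi_1$ by a convex combination $\sum_j\lambda_jT^{s_j}\Phi_1$, and let $F_j$ be the factor of $T^{s_j}\Phi_1$ in the coordinate $x_0$. Then $\E(T^s\Phi_0\cdot T^{s_j}\Phi_1\mid x_0)$ is the product of $F_j$ and a dual function for $\bB$. This proves the claim.

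By~\ref{B3}, the function $\one_A$ is a limit of multiples of elements of $\CU$. The orthogonal projection of a vector onto the $\Aut_0$-invariant vectors lies in the closed convex hull of its orbit, so this projection preserves $\CU$. By Lemma~\ref{lem:symmetric}, the approximants can be taken to be symmetric.

Next we check that elements of $\CU$ are almost periodic. For almost every $\omega$, the sums in~\eqref{eq:UAP} lie in the image of the unit ball of $\ell^2(\lambda)$ under the operator $c\mapsto\sum_j\lambda_jc_jF_j$ into $L^2(\nu_\omega)$. This operator has Hilbert--Schmidt norm at most $1$. The image therefore lies within $\varepsilon$ of the unit ball of a subspace of dimension at most $\varepsilon^{-2}$. It can thus be divided into sets of diameter at most $3\varepsilon$ whose number depends only on $\varepsilon$. As $\eta=2^{-n}\to0$, the errors in~\eqref{eq:UAP} tend to zero in $L^2(\nu_\omega)$ for each $s$ and almost every $\omega$. The first assertion follows.

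For the second, let $\eta>0$. We have shown that there are finitely many bounded functions $F_j$ such that every $T^s\one_A$, for $s\in K_I$, is within $\eta$ of a combination of the $F_j$ with uniformly bounded $Y$-measurable coefficients. We may take the $F_j$ to be cylinder functions. Since $\Aut_0$ preserves $A$, $Y$, and $K_I$, we may move their indices outside $I'$. Applying $\E(\cdot\mid\CC)$ then replaces the $F_j$ by $\CE$-measurable functions without increasing the error. Thus every $T^s\one_A$ is measurable with respect to $Y\vee\CE$.
\end{proof}

\subsection{Removing parameters}
PET induction produces subgroups that depend on auxiliary variables, while $Y$ is defined using only stable subgroups. The next proposition closes this gap.

\begin{proposition}\label{prop:parameters}
Let $W\subseteq I$ be finite and let $J_1,\dots,J_q\subseteq I$ be intervals disjoint from $W$. For $1\leq i\leq q$, let $g_i\notin K$ be pointed, with a parameter $w_i$ whose indices lie in $W$ and to the left of $J_i$. Set $G_i=G(g_i,w_i,J_i)$. Then
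\[
\E\bigl(f\mid Y[\{G_1,\dots,G_q\}]\bigr)=0.
\]
\end{proposition}

\begin{proof}
Surround the points $a\in W$ by disjoint intervals $O_a\subseteq I$ that miss $J_1,\dots,J_q$, and choose $a=a^1<a^2<\cdots$ in $O_a$. Replacing each $a$ by $a^j$ turns $w_i$ into a tuple $w_i^j$ and turns $G_i$ into a group $G_i^j$. For fixed $i$, the tuples $w_i^j$ are parallel. For $n\geq1$, let $\CH_n$ be the family of all groups
\[
K_I+G_{i_1}^{j_1}+\dots+G_{i_n}^{j_n}\qquad\text{with }j_1,\dots,j_n\text{ distinct}.
\]

\emph{Step 1: $\E(f\mid Y[\CH_n])=0$ for large $n$.} Let $N_i$ be the length of $w_i$ and take $n\geq\sum_ir(N_i)$. For each member of $\CH_n$, there are $i$ and a set $S$ of size $r(N_i)$ such that this member contains
\begin{equation}\label{eq:entry}
H=K_J+\sum_{j\in S}G(g_i,w_i^j,J)
\end{equation}
for every interval $J\subseteq J_i$. By monotonicity of box factors, it suffices to prove that $\Lambda_{\bB,\bH}(f)=0$ when each entry of $\bH$ lies in $\CL$ or has the form~\eqref{eq:entry}, and the intervals of the entries are pairwise disjoint.

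Consider an entry $H$ of the form~\eqref{eq:entry}, and let $\bC$ be the list of the other entries of $(\bB,\bH)$. No variable with index in $J$ occurs in $\bC$. Since $f$ is symmetric, the functions $\Psi=\Delta_hf$ formed from $\bC$ are $J$-free. Let $L\supsetneq K$ be the stable subgroup generated by $K$ and the instances of $g_i$. By Lemmas~\ref{lem:tame}\eqref{ta2} and~\ref{lem:stable}\eqref{st3}, the function $E_H\Psi$ is $L_J$-invariant, and so $\|E_H\Psi\|_2\leq\|E_{L_J}\Psi\|_2$. By~\ref{B2}, we obtain $0\leq\Lambda_{\bC,H}(f)\leq\Lambda_{\bC,L_J}(f)$. Replacing the entries one at a time, we reach a list with all entries of $\bH$ in $\CL$. For this list $\Lambda_{\bB,\bH}(f)=0$, because $\E(f\mid Y)=0$.

\emph{Step 2: if $n\geq1$ and $\E(f\mid Y[\CH_{n+1}])=0$, then $\E(f\mid Y[\CH_n])=0$.} Let $\CG_1\subseteq\CH_n$ be finite. Shifting the superscripts gives copies $\CG_1,\CG_2,\dots$ that use disjoint sets of superscripts. The sum of two groups from different copies contains a member of $\CH_{n+1}$. By Lemma~\ref{lem:concat}, the functions $\E(f\mid Y[\CH_{n+1}\cup\CG_t])$, for $t\in\N$, are pairwise orthogonal. By Bessel's inequality their norms tend to zero, and hence so do the norms of $\E(f\mid Y[\CG_t])$.

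On the other hand, $\CG_t$ is the image of $\CG_1$ under an element of $\Aut$ supported in $\bigcup_aO_a$, and this element preserves $f$, $\bB$, and $\CL$. Thus the norm of $\E(f\mid Y[\CG_t])$ does not depend on $t$, and so it is zero. As $\CG_1$ is arbitrary, Step 2 follows.

\emph{Step 3.} By the first two steps, $\E(f\mid Y[\CH_1])=0$. Each $K_I+G_i$ belongs to $\CH_1$. By Lemma~\ref{lem:concat}, the factors $Y[\CH_1\cup\{K_I\}]$ and $Y[\CH_1\cup\{G_1,\dots,G_q\}]$ are relatively independent over $Y[\CH_1]$. The function $f$ is measurable with respect to the first of these, so it is orthogonal to the second.
\end{proof}

\subsection{Independence in the remaining directions}
In this subsection all variables have indices in $I'$. We say that a finite set $\Sigma\subseteq\Gamma_{I'}$ \emph{detects} $f$ if
\begin{equation}\label{eq:detect}
\E\Bigl(f\cdot\prod_{\gamma\in\Sigma}T^\gamma f_\gamma\Bigm|Y\Bigr)\neq0
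\end{equation}
for some $\CC$-measurable functions $f_\gamma$ bounded by $1$. The empty set does not detect $f$. Since $\CC$ is $K_I$-invariant, detection depends only on the classes of the elements of $\Sigma$ modulo $K$. Once representatives for these classes are chosen, Lemma~\ref{lem:compact} allows us to take the $f_\gamma$ to be $\CE$-measurable. They are then unaffected when variables are relabeled within $I'$.

We consider polynomials $\gamma(z;y)$ in a block $y$ and a possibly empty tuple $z$ of earlier variables. For $z<y_1<\dots<y_N$, write
\begin{equation}\label{eq:expand}
\gamma^{[N]}=\gamma(z;y_1+\dots+y_N)=\sum_{e\subseteq\{1,\dots,N\}}(\partial_{|e|}\gamma)\bigl(z;(y_i)_{i\in e}\bigr).
\end{equation}
Here $\partial_j\gamma$ is the sum of the monomials of $\gamma^{[j]}$ that involve each of the blocks $y_1,\dots,y_j$. Define $\deg_K\gamma$ to be the largest $j\geq1$ with $\partial_j\gamma\notin K$, and to be $0$ if there is none. If $\deg_K\gamma=j\geq1$, the \emph{leading term} of $\gamma$ is the class of $\partial_j\gamma$ modulo $K$. In this subsection, degree always means $\deg_K$.

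\begin{lemma}[The linear case]\label{lem:linear}
If $\gamma_1,\dots,\gamma_q$ have degree $1$ and $N\geq q$, then $\{\gamma_1^{[N]},\dots,\gamma_q^{[N]}\}$ does not detect $f$.
\end{lemma}

\begin{proof}
Let $h_i\neq0$ be the sum of the components of $\partial_1\gamma_i$ that are not in $K$. Modulo $K$, the polynomial $\gamma_i^{[N]}$ equals
\[
\xi_i=\gamma_i(z;0)+\sum_{j=1}^Nh_i(z;y_j).
\]
Let $x_{a_i}$ be the last variable occurring in $h_i(z;y_i)$, which belongs to the block $y_i$. Let $g_i(w_i;x_{a_i})$ be the sum of the components of $h_i(z;y_i)$ that involve this variable. Then $g_i$ is pointed, and $g_i\notin K$ by Lemma~\ref{lem:stable}\eqref{st1}. None of $x_{a_1},\dots,x_{a_q}$ occurs in any $w_i$. Setting $\tau(a)=\sum_jg_j(w_j;x_{a_j})$ for $a=(a_1,\dots,a_q)$, we see that $\xi_i-\tau(a)$ does not involve $x_{a_i}$.

Suppose that $\{\xi_1,\dots,\xi_q\}$ detects $f$. Then there are $\CE$-measurable functions $f_i$ bounded by $1$ and a list $\bH$ from $\CL$ such that
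\[
\eta=\Lambda_{\bB,\bH}\Bigl(f\prod_iT^{\xi_i}f_i\Bigr)\neq0.
\]
We may shrink the intervals of $\bH$ so that they miss $a_1,\dots,a_q$. Choose disjoint intervals $J_i\subseteq I'$ with $a_i\in J_i$ that miss the intervals of $\bH$ and all other indices in use. Moving each $a_i$ within $J_i$ does not change $\eta$. Let $F$ and $F_i$ be the tensor powers of $f$ and $f_i$ on the cube. For all $a\in J_1\times\dots\times J_q$, we have
\[
\eta=\int T^{-\tau(a)}F\cdot\prod_iT^{\xi_i-\tau(a)}F_i\d\nu^{\bB,\bH},
\]
and the $i$th factor in the product is independent of $a_i$. We average each $a_i$ over a finite set $S_i\subseteq J_i$ and apply the Cauchy--Schwarz inequality $q$ times. This gives
\begin{equation}\label{eq:box}
\eta^{2^q}\leq\E_{a^0,a^1\in S_1\times\dots\times S_q}\ \Lambda_{\bB,\bH}\Bigl(\prod_{\epsilon\in\{0,1\}^q}T^{-\tau(a_1^{\epsilon_1},\dots,a_q^{\epsilon_q})}f\Bigr).
\end{equation}

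Set $G_i=G(g_i,w_i,J_i)$. Suppose that $\Psi$ is bounded and $J_i$-free, that no index in $J_i$ occurs in a list $\bC$, and that $b,b'\in J_i$ are distinct. By~\ref{B2} and Lemma~\ref{lem:tame}\eqref{ta1}, applied to the functions $\Delta_h\Psi$, we have
\[
\Lambda_{\bC}\bigl(T^{-g_i(w_i;x_b)}\Psi\cdot T^{-g_i(w_i;x_{b'})}\Psi\bigr)=\Lambda_{\bC,G_i}(\Psi).
\]
Applying this for $i=1,\dots,q$ in turn, we find that every term in~\eqref{eq:box} with $a_i^0\neq a_i^1$ for all $i$ equals $\Lambda_{\bB,\bH,G_1,\dots,G_q}(f)$. This vanishes by Proposition~\ref{prop:parameters}. Letting $|S_i|\to\infty$ gives $\eta=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:PET}
Let $\Sigma$ be a finite set of polynomials $\gamma(z;y)$ of positive degree. For all sufficiently large $N$, the set $\Sigma^{[N]}=\{\gamma^{[N]}:\gamma\in\Sigma\}$ does not detect $f$.
\end{proposition}

\begin{proof}
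We may assume that $\Sigma\neq\emptyset$. Let $\sigma\in\Sigma$ have maximal degree $j$, and let $\Theta$ be the set of elements of positive degree in $(\Sigma\cup\{0\})-\sigma$. Note that $-\sigma\in\Theta$. The \emph{weight} of $(\Sigma,\sigma)$ is the vector that counts the distinct leading terms in $\Theta$ of degrees $d,d-1,\dots,1$. We use induction on the weight, ordered lexicographically. If $j=1$ we apply Lemma~\ref{lem:linear}, so assume that $j\geq2$.

Take blocks $u,u'$ with $z<u<u'<y$, regard $(z,u,u')$ as the new tuple of earlier variables, and write $\gamma^u=\gamma(z;u+y)$. By~\eqref{eq:expand},
\begin{equation}\label{eq:shift}
\partial_i(\gamma^u)=\partial_i\gamma+(\partial_{i+1}\gamma)(z;u,y_1,\dots,y_i).
\end{equation}
Hence $\gamma^u$ and $\gamma^{u'}$ have the same degree and leading term as $\gamma$. Define
\[
\Sigma'=\{\sigma^u+\theta^u:\theta\in\Theta,\ \theta\neq-\sigma\}\cup\{\sigma^u+\theta^{u'}:\theta\in\Theta\}.
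\]

All elements of $\Sigma'$ have positive degree. For $\theta\neq-\sigma$, this follows from Lemma~\ref{lem:stable}\eqref{st1}, since setting $u=u'=0$ gives $\sigma+\theta\in\Sigma$. For the remaining element, setting $u'=0$ in $\partial_{j-1}(\sigma^u-\sigma^{u'})$ gives a relabeling of $\partial_j\sigma\notin K$ by~\eqref{eq:shift}, and $j-1\geq1$.

Next we find $\sigma'\in\Sigma'$ of maximal degree for which the weight drops. If all elements of $\Theta$ have degree $j$ and the same leading term, then all elements of $\Sigma'$ have degree less than $j$, and any $\sigma'$ of maximal degree works. Otherwise, choose $\theta_0\in\Theta$ of minimal degree. If this degree is $j$, choose $\theta_0$ with a leading term different from that of $-\sigma$. Then $\sigma'=\sigma^u+\theta_0^u$ lies in $\Sigma'$ and has degree $j$, and
\[
(\Sigma'\cup\{0\})-\sigma'=\{\theta^u-\theta_0^u,\ \theta^{u'}-\theta_0^u:\theta\in\Theta\}.
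\]
This set has the same leading terms as $\Theta$ in degrees above $\deg_K\theta_0$, and has one leading term fewer in degree $\deg_K\theta_0$. So the weight drops in both cases.

It remains to show that if $\Sigma^{[N+1]}$ detects $f$, then so does $(\Sigma')^{[N]}$. Use the blocks $u<y_1<\dots<y_N$ to form $\Sigma^{[N+1]}$. If $\deg_K(\gamma-\sigma)=0$, then modulo $K$ we can replace $\gamma^{[N+1]}$ by $\sigma^{[N+1]}+(\gamma-\sigma)(z;0)$. Translating~\eqref{eq:detect} by $-\sigma^{[N+1]}$, we obtain
\[
\E(F\cdot V_u\mid Y)\neq0,\qquad\text{where }V_u=\prod_{\theta\in\Theta}T^{(\theta^u)^{[N]}}f_\theta.
\]
Here $f_{-\sigma}=f$, the $f_\theta$ are $\CE$-measurable, and $F$ is a product of translates of $\CE$-measurable functions by polynomials in $z$. All of these functions are bounded by $1$.

The norm of $\E(F\cdot V_u\mid Y)$ is the same for all positions of $u$ between $z$ and $y_1$. Take infinitely many positions $u_1<u_2<\cdots$. By Bessel's inequality in $L^2(\nu_\omega)$, the functions $V_{u_i}$ cannot be pairwise orthogonal conditionally on $Y$. Thus $\E(V_uV_{u'}\mid Y)\neq0$ for some $u<u'$. Translating by $(\sigma^u)^{[N]}$ shows that $(\Sigma')^{[N]}$ detects $f$.
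\end{proof}

\section{Lifting recurrence}\label{sec:lifting}

We keep the notation of Section~\ref{sec:setup}.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\gamma_1(y),\dots,\gamma_k(y)\in\Gamma$. Say that $\gamma_i$ and $\gamma_j$ are equivalent if $\deg_K(\gamma_i-\gamma_j)=0$. Choose a representative in each class, let $\bar\gamma_i$ be the representative of $\gamma_i$, and set $\kappa_i=\gamma_i-\bar\gamma_i$. By~\eqref{eq:expand}, we have $\kappa_i^{[n]}\in K$ for all $n$.

Differences of distinct representatives have positive degree. By Proposition~\ref{prop:PET}, there is $N_0$ such that for $n\geq N_0$ and blocks in $I'$, the sets $T^{-\bar\gamma^{[n]}}A$ are conditionally independent over $Y$ as $\bar\gamma$ ranges over the distinct representatives. Consequently, for all $t\in\Gamma$ and $n\geq N_0$,
\begin{equation}\label{eq:independent}
\E\Bigl(\prod_{i=1}^kT^{t+\bar\gamma_i^{[n]}}\one_A\Bigm|Y\Bigr)\geq\prod_{i=1}^kT^{t+\bar\gamma_i^{[n]}}\E(\one_A\mid Y).
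\end{equation}

Set $\beta=\nu(A)/2$ and choose $\varepsilon>0$ with $9k\varepsilon^2<\beta^k$. By Lemma~\ref{lem:compact}, there is a symmetric almost periodic function $\varphi$ such that
\[
B=\bigl\{\E(\one_A\mid Y)>\beta\bigr\}\cap\bigl\{\E(|\one_A-\varphi|^2\mid Y)<\varepsilon^2\bigr\}
\]
has positive measure. By Lemmas~\ref{lem:symmetric} and~\ref{lem:base}, the set $B$ is recurrent. Let $C$ be the number of classes associated to $\varphi$ and $\varepsilon$.

Write $y_\alpha=\sum_{j\in\alpha}y_j$. We apply Theorem~\ref{th:PHJ}, with $C$ colors, to the $2k$ maps
\[
\alpha\mapsto\bigl(\bar\gamma_i(y_\alpha),\kappa_i(y_\alpha)\bigr)\qquad\text{and}\qquad\alpha\mapsto\bigl(\bar\gamma_i(y_\alpha),0\bigr)
\]
into $\Gamma\times\Gamma$, which have the required form by~\eqref{eq:expand}. We obtain $N$ and a finite set $\CW$ of pairs of polynomials in $(y_1,\dots,y_N)$. We regard this tuple as a single block. Since $B$ is recurrent, there is $N'\geq N_0$ such that
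\[
B^*=\bigcap_{(t,s)\in\CW}T^{-\hat t-\hat s}B
\]
has positive measure. Here the hat means that $(y_1,\dots,y_N)$ is replaced by a sum of $N'$ successive copies of it, all placed in $I'$.

Under this replacement, $y_\alpha$ becomes a sum $\hat y_\alpha$ of $|\alpha|N'$ successive copies of $y$. Hence $\kappa_i(\hat y_\alpha)\in K_I$, and so $\hat s\in K_I$ for all $(t,s)\in\CW$. Moreover, \eqref{eq:independent} applies to the polynomials $\bar\gamma_i(\hat y_\alpha)$ for every $\alpha\neq\emptyset$.

Fix $\omega\in B^*$ outside a suitable null set. For each $t$, divide the functions $T^{\hat s}\varphi$ with $(t,s)\in\CW$ into $C$ numbered classes of diameter at most $\varepsilon$ in $L^2(\nu_{T^{\hat t}\omega})$. Color $(t,s)$ by the number of its class. By Theorem~\ref{th:PHJ}, there are $(t,s)$ and $\alpha\neq\emptyset$ such that for every $i$, the pairs
\[
\bigl(t+\bar\gamma_i(y_\alpha),\,s+\kappa_i(y_\alpha)\bigr)\qquad\text{and}\qquad\bigl(t+\bar\gamma_i(y_\alpha),\,s\bigr)
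\]
lie in $\CW$ and have the same color. These two pairs have the same first coordinate. Setting $\xi=\hat t+\hat s$, it follows that
\[
\bigl\|T^{\xi+\gamma_i(\hat y_\alpha)}\varphi-T^{\xi+\bar\gamma_i(\hat y_\alpha)}\varphi\bigr\|_{L^2(\nu_\omega)}\leq\varepsilon.
\]
Since $\omega\in B^*$, the same inequality holds with $\one_A$ in place of $\varphi$ and $3\varepsilon$ in place of $\varepsilon$. Combining this with~\eqref{eq:independent}, we obtain
\[
\nu_\omega\Bigl(\bigcap_{i=1}^kT^{-\xi-\gamma_i(\hat y_\alpha)}A\Bigr)\geq\nu_\omega\Bigl(\bigcap_{i=1}^kT^{-\xi-\bar\gamma_i(\hat y_\alpha)}A\Bigr)-9k\varepsilon^2\geq\beta^k-9k\varepsilon^2>0.
\]
There are only countably many pairs $(\xi,\alpha)$, so for one of them the left side is positive on a set of $\omega$ of positive measure. Integrating and using the invariance of $\nu$, we conclude that $\nu\bigl(\bigcap_iT^{-\gamma_i^{[n]}}A\bigr)>0$ for $n=|\alpha|N'$. Thus $A$ is recurrent.
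\end{proof}

This completes the proof of Theorem~\ref{th:tame}, and hence of Theorems~\ref{th:combinatorial} and~\ref{th:ergodic}.

\appendix
\section{Proof of Lemma~\ref{lem:concat}}\label{app:concat}

We return to an arbitrary system $(X,\mu,T)$ for a countable abelian group $\Gamma$. For a list $\bH'=(H'_1,\dots,H'_q)$ and a subgroup $H$, write $\bH'+H=(H'_1+H,\dots,H'_q+H)$. The main step uses the magic extension of Host~\cite{Host}.

\begin{lemma}\label{lem:onestep}
If $u\in L^2(Z(\bC,H))$, then $\E(u\mid Z(\bC,\bH'))=\E(u\mid Z(\bC,\bH'+H))$.
\end{lemma}

\begin{proof}
By~\ref{B3}, we may assume that $u$ is a dual function for $(\bC,H)=(C_1,\dots,C_\ell)$, where $C_\ell=H$. Let $\tilde X$ be the cube with the measure $\mu^{\bC,H}$. By~\ref{B1}, it carries an action of $\Gamma\oplus\tilde C_1\oplus\dots\oplus\tilde C_\ell$, in which $\Gamma$ acts diagonally and $\tilde C_i$ is a copy of $C_i$ acting on the coordinates with $\epsilon_i=0$. This group acts on $X$ through the sum map, and the coordinate $x_0$ is a factor map. Grouping the vertices $\epsilon\neq0$ by their first nonzero entry, we can write $u=\E(u_1\cdots u_\ell\mid X)$, where $u_i$ is bounded and $\tilde C_i$-invariant.

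Consider the box factors
\[
\tilde Z=Z(\tilde C_1,\dots,\tilde C_{\ell-1},\bH')\quad\supseteq\quad\tilde Z'=Z(\tilde C_1,\dots,\tilde C_{\ell-1},\bH'+\tilde C_\ell)
\]
of $\tilde X$. The functions $u_1,\dots,u_{\ell-1}$ are $\tilde Z'$-measurable. By~\ref{B2}, the functionals $\Lambda$ of these two lists agree on $\tilde C_\ell$-invariant functions. Applying this to $u_\ell-\E(u_\ell\mid\tilde Z')$ gives $\E(u_\ell\mid\tilde Z)=\E(u_\ell\mid\tilde Z')$, and so
\begin{equation}\label{eq:magic}
\E(u_1\cdots u_\ell\mid\tilde Z)=\E(u_1\cdots u_\ell\mid\tilde Z').
\end{equation}
Dual functions on $X$ lift to dual functions on $\tilde X$, and lifting preserves the functionals $\Lambda$. Thus projection onto a box factor commutes with lifting. Taking adjoints, it also commutes with $\E(\cdot\mid X)$. Applying $\E(\cdot\mid X)$ to~\eqref{eq:magic} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:concat}]
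Let $u\in L^2(Z(\bC,H_1,\dots,H_n))$ and $v\in L^2(Z(\bC,\bH'))$. Here $\bC$ consists of $\bB$ followed by a list from $\CH$, the groups $H_i$ lie in $\CG$, and $\bH'$ is a list from $\CG'$. Replace $u$ by its conditional expectation onto $Z(\bC,H_2,\dots,H_n,\bH')$. This preserves $\langle u,v\rangle$ and does not increase $\|u\|_2$. By Lemma~\ref{lem:onestep}, the new function is measurable with respect to $Z(\bC,\bH'+H_1,H_2,\dots,H_n)$.

We add $\bH'+H_1$ to $\bC$ and repeat with $H_2,\dots,H_n$. Each of the added groups contains a member of $\CH$, so we end with a function that is measurable with respect to $Z_{\bB}[\CH]$. Hence
\[
|\langle u,v\rangle|\leq\|u\|_2\,\bigl\|\E(v\mid Z_{\bB}[\CH])\bigr\|_2.
\]
By density, this holds for all $u\in L^2(Z_{\bB}[\CH\cup\CG])$ and $v\in L^2(Z_{\bB}[\CH\cup\CG'])$. Taking $v$ orthogonal to $Z_{\bB}[\CH]$ gives the relative independence.
\end{proof}

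\end{document}
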